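\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Alex}{Alex}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The Gluing Conjecture in Alexandrov Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be glued along the boundary from finitely many compact Alexandrov $n$-spaces with curvature $\ge\kappa$. We prove that $Y$ has curvature $\ge\kappa$ if and only if the gluing preserves lengths and the tangent cones of $Y$ are Alexandrov cones. This is the \emph{gluing conjecture} of N.~Li, which was open in dimensions $n\ge3$. Combined with Lipschitz-volume rigidity, it characterizes all Alexandrov spaces of relatively maximum volume.
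\end{abstract}

\maketitle

\section*{Introduction}

Write $\Alex^n(\kappa)$ for the class of compact Alexandrov $n$-spaces with curvature $\ge\kappa$, and let $X$ be a disjoint union of finitely many of them. The image $Y$ of $X$ under a distance non-increasing map has $\vol(Y)\le\vol(X)$. Li and Rong \cite{LR} asked for the Alexandrov spaces $Y$ attaining equality, the spaces of \emph{relatively maximum volume}. They classified them when $X$ is a ball about the vertex of a cone and the map is the gradient-exponential map, and conjectured that in general $Y$ is glued from $X$.

Call an onto map $f:X\to Y$ a \emph{boundary gluing} if $Y$ is connected, no interior point of $X$ is identified with another point, and $Y$ carries the quotient metric. The conjecture of Li and Rong was proved by Li.

\begin{thm}[\cite{Li1}]\label{LV}
If $Y\in\Alex^n(\kappa)$, $\vol(Y)=\vol(X)$ and $f:X\to Y$ is distance non-increasing and onto, then $f$ is a boundary gluing and preserves the lengths of paths.
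\end{thm}

The other half of the problem is to decide which gluings occur.

\begin{conj}[Gluing conjecture, \cite{Li1}; see also \cite{Li3,GL}]\label{conj}
Let $f:X\to Y$ be a boundary gluing. Then $Y\in\Alex^n(\kappa)$ if and only if
\begin{itemize}
\item[(P)] $f$ preserves the lengths of paths, and
\item[(T)] for any $y\in Y$ and $r_i\to0$, a subsequence of $(r_i^{-1}Y,y)$ converges to the cone over a space in $\Alex^{n-1}(1)$, based at its vertex.
\end{itemize}
\end{conj}

Ge and Li phrase (T) as the condition that the tangent cones of $X$ glue to Alexandrov spaces; see \cite[Lemma 1.5]{GL} and Lemma \ref{fiber} below. Our main result is the following.

\begin{thmA}
Conjecture \ref{conj} holds for every $n\ge2$.
\end{thmA}

Several cases were known. Petrunin \cite{Pet1} glued two spaces along their entire boundaries, extending Perelman's doubling theorem. Mitsuishi \cite{Mi} treated self-gluings by an involution and partial gluings along extremal subsets. The closest result is due to Ge and Li \cite{GL}. They determined the gluing near points where $X$ is almost a half-space, and proved the conjecture when the other points of the glued boundary form a discrete set. This settles $n=2$. For $n\ge3$ it leaves out the basic case of three spaces meeting along an edge with dihedral angles near $2\pi/3$, where no two of the spaces glue to an Alexandrov space.

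Theorems \ref{LV} and A together answer the question of \cite{LR}.

\begin{cor}\label{max}
The Alexandrov $n$-spaces of volume $\vol(X)$ which are distance non-increasing images of $X$ are exactly the boundary gluings of $X$ satisfying {\rm(P)} and {\rm(T)}. All of them have curvature $\ge\kappa$.
\end{cor}

Theorem A also extends the classical criterion for polyhedra to curved simplices.

\begin{cor}\label{simplex}
Let $Y$ be a closed connected PL $n$-manifold. Suppose that each $n$-simplex of a triangulation carries a smooth Riemannian metric making it a space in $\Alex^n(\kappa)$, and that these metrics agree on common faces. Then $Y\in\Alex^n(\kappa)$ if and only if the dihedral angles add up to at most $2\pi$ at every point of every $(n-2)$-simplex.
\end{cor}

\begin{remark}
It was proposed in \cite{GL} to deduce Conjecture \ref{conj} from a more general one: a set of zero $(n-1)$-measure along which (T) holds should be removable for a lower curvature bound. That statement is false. Let $u$ be the logarithmic potential of the standard probability measure on the middle-thirds Cantor set in $\mathbb C$. The metric $e^{2u}|dz|^2$ is continuous, so its tangent cones are Euclidean, and it is flat off a set of length zero. But it is asymptotic to a cone of angle $4\pi$, so it is not nonnegatively curved. Our proof uses the finer structure that a gluing provides.
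\end{remark}

Here is an outline of the proof. Let $S$ be the closed set where $Y$ fails to have curvature $\ge\kappa$ locally. By \cite{GL} it lies in the edges of the pieces. It may have positive $(n-2)$-measure, and edges may be fat Cantor sets (cf.\ \cite{LiN}). A geodesic might spiral into $S$ through infinitely many changes of piece, so we do not follow geodesics. We show instead that solutions of $\Delta u=\tau^2u$ have bounded gradient near a Baire generic point of $S$. This yields a Laplacian comparison, which forces almost every geodesic to miss $S$, and triangle comparison follows.

Gradient bounds have been used in this way to extend Ricci bounds across singular sets of codimension greater than two; see \cite{DWWW,HS,AS}. Codimension two is critical: blow-up gives only $|\nabla u|\le C\dist(\cdot,S)^{-\epsilon}$, which is not enough for the cutoff argument. On a surface one is saved by the subharmonicity of $\log|\nabla u|$. Our main technical result, Theorem \ref{split}, says that most $t$-balls along $S$ split off $\R^{n-2}$ with an error which is a \emph{power} of $t$. It follows that the Hessian of $u$ has rank two up to an integrable error, and the two-dimensional argument goes through. The power rate comes from concave functions on the pieces. Condition (P) is what makes the splittings of different pieces agree.

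\smallskip
Section 1 describes the limit gluings at a generic point of $S$.

Section 2 proves the splitting theorem.

Section 3 proves the gradient estimate.

Section 4 proves Theorem A and its corollaries.

\section{Limit gluings}

From now on $f$ is a boundary gluing satisfying (P) and (T). By \cite{GL} we may assume $n\ge3$, and we put $k=n-2$. Let $U\subseteq Y$ be the open set of points having a neighborhood with curvature $\ge\kappa$, and let $S=Y\setminus U$. We assume $S\neq\varnothing$ and work towards a contradiction.

We write $\theta(x)=\vol(\Sigma_x)/\vol(S^{n-1}_1)$ for the density, and $d_\partial$ for the intrinsic metric of $\partial X$. A \emph{boundary geodesic} is a locally shortest path for $d_\partial$. Concavity is understood on the double, as in \cite{Pet2}. Besides the basic theory in \cite{BGP}, we use the following facts about Alexandrov spaces.

\begin{itemize}
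\item[(F1)] Gradient flows of semiconcave functions preserve $\partial X$. The metric $d_\partial$ is locally bi-Lipschitz to the metric of $X$. A $\lambda$-concave function is $\lambda$-concave along boundary geodesics \cite{PP,Pet2}. Under non-collapsed convergence, volumes, boundaries and the metrics $d_\partial$ converge \cite{BGP,Ka,Pet1}.
\item[(F2)] For tangent vectors $u_i$ at a point and $\lambda_i\ge0$, one has $\sum\lambda_i\lambda_j\ip{u_i}{u_j}\ge0$ \cite{LS}. Hence $-\sum\lambda_i\ip\xi{u_i}\le|\xi|\big(\sum\lambda_i\lambda_j\ip{u_i}{u_j}\big)^{1/2}$ for every tangent vector $\xi$.
\item[(F3)] Each point has arbitrarily small compact convex neighborhoods. For any $\delta>0$, some neighborhood carries a $(-1)$-concave $\delta$-Lipschitz function. This is Perelman's construction; see \cite[\S7]{Pet2} or \cite[\S3]{LeN}.
\item[(F4)] A compact ball of radius $r\le1$ in a locally Alexandrov $n$-space, whose concentric half has volume $\ge vr^n$, contains an Alexandrov space which contains the concentric ball of radius $c(n,\kappa,v)r$ \cite{LeN}.
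\end{itemize}

The definition of the quotient metric gives
\begin{equation}\label{quot}
\min\{|xx'|,\ \dist(x,\partial X)+\dist(x',\partial X)\}\le|f(x)f(x')|\le|xx'|.
\end{equation}
In particular $S\subseteq f(\partial X)$.

\begin{lem}\label{fiber}
For any $y\in Y$ the set $f^{-1}(y)$ is finite, every tangent cone at $y$ has density $\sum_{f(x)=y}\theta(x)\le1$, and $|yf(x)|/\dist(x,f^{-1}(y))\to1$ as $f(x)\to y$.
\end{lem}

\begin{proof}
Let $T=\lim(r_i^{-1}Y,y)$ and $x_1,\dots,x_m\in f^{-1}(y)$. Along a subsequence $f$ converges to a map $F:\coprod T_{x_j}X\to T$ satisfying \eqref{quot}. So $F$ is injective and locally isometric on the interior. An interior ray $s\mapsto s\xi$ is mapped to a local geodesic of the cone $T$, and therefore $|F(s\xi)|^2=s^2+\alpha s+\beta$ for $s>0$. This lies between $0$ and $s^2$, so $\alpha=\beta=0$. Thus $F$ maps rays isometrically to rays and commutes with dilations.

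Comparing unit balls gives $\sum\theta(x_j)\le1$, so $f^{-1}(y)$ is finite. If $f(p_i)\to y$, the choice $r_i=\dist(p_i,f^{-1}(y))$ proves the last assertion. That assertion implies that $F$ is onto when all of $f^{-1}(y)$ is used, which gives the density of $T$.
\end{proof}

So the tangent cones of $Y$ are glued from those of $X$, as assumed in \cite{GL}. Fix a small $\epsilon_0<\frac12\inf_X\theta$ and call a boundary point $x$ \emph{flat} if $\theta(x)>\frac12-\epsilon_0$. This is an open condition. Flat points are $(n-1,\delta)$-strained, with $\delta\to0$ as $\epsilon_0\to0$, and the boundary is an $(n-1)$-manifold near them \cite[12.9.1]{BGP}.

\begin{lem}[{\cite[\S\S1--2]{GL}}]\label{GL}
If $f^{-1}(y)$ consists of one or two flat points, then $y\in U$. If it consists of two flat points $x,x'$, then near them the gluing is given by a $d_\partial$-isometry between neighborhoods of $x$ and $x'$ in $\partial X$.
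\end{lem}

Call distinct flat points with the same image \emph{partners}. By Lemma \ref{fiber} their fiber has no third point. Hence a path of flat points starting at a point with a partner has a partner path of the same length. The partner path continues until it approaches a non-flat point or meets the original path. The partner of a boundary geodesic is a boundary geodesic.

Condition (T) is not uniform in $y$. We recover uniformity at a generic point.

\begin{lem}\label{generic}
There is $y_0\in S$, with $f^{-1}(y_0)=\{x_1,\dots,x_m\}$, such that each $b\in S$ near $y_0$ has exactly one preimage $b_j$ near each $x_j$ and no other preimage. Moreover, as $b\to y_0$ in $S$, $x\to x_j$ and $r\to0$:
\begin{itemize}
\item[(a)] $|bf(x)|/|b_jx|\to1$;
\item[(b)] $(r^{-1}X,b_j)\to T_{x_j}X$;
\item[(c)] $(r^{-1}Y,b)$ subconverges to a cone over a space in $\Alex^{n-1}(1)$.
\end{itemize}
\end{lem}

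\begin{proof}
Let $E_{i,l}$ be the set of $b\in S$ such that
\begin{itemize}
\item $f^{-1}(b)$ is $1/l$-separated;
\item $|bf(x)|\ge(1-1/i)\min\{\dist(x,f^{-1}(b)),1/l\}$ for all $x\in X$;
\item for $x\in f^{-1}(b)$ and $r,r'\le1/l$, the balls $r^{-1}\bar B_r(x)$ and $r'^{-1}\bar B_{r'}(x)$ are at pointed Gromov-Hausdorff distance $\le1/i$;
\item for $r\le 1/l$, the ball $r^{-1}\bar B_r(b)$ is at distance $\le1/i$ from the class of unit balls of the cones in (T).
\end{itemize}
Along a convergent sequence in $E_{i,l}$, the second condition forces the fibers to converge to the whole fiber of the limit. So $E_{i,l}$ is closed. By Lemma \ref{fiber} and (T), $\bigcup_lE_{i,l}=S$ for each $i$. Baire's theorem gives a point $y_0$ which, for every $i$, is interior in $S$ to some $E_{i,l}$. The assertions follow, since balls of a fixed radius depend continuously on the center.
\end{proof}

We work in a small neighborhood of $y_0$, which will be shrunk finitely many times, and we call the neighborhoods of the $x_j$ \emph{sheets}. The constants $C,c>0$ may depend on $f$ and $y_0$. Put $d=\dist(\cdot,S)$.

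Blowing up as in Lemma \ref{generic} gives a \emph{limit gluing} $F:\coprod T_{x_j}X\to T$, which is onto and satisfies \eqref{quot}, and a limit $S_\infty\subset T$ of $S$. We may take base points converging to any point of $S_\infty$. So each point of $S_\infty$ is a vertex of $T$ and has one preimage in each $T_{x_j}X$, which is also a vertex. As in Lemma \ref{fiber}, $F$ preserves the distance to these vertices and commutes with the dilations about them. The vertices of a nonnegatively curved cone form a Euclidean factor. Therefore, if $S_\infty$ spans a flat of dimension $e$, then
\begin{equation}\label{product}
F=\mathrm{id}_{\R^e}\times F'.
\end{equation}
By Lemma \ref{GL} some $T_{x_j}X$ is not a half-space, so $e\le k$.

Choose $\delta_0=\delta_0(n)$ so small that the unit ball of $\R^{k-1}$ is covered by at most $\delta_0^{1/2-k}$ sets of diameter $\delta_0/2$. For $b\in S$, call $\bar B_r(b)$ \emph{thin} if $S\cap\bar B_r(b)$ is covered by at most $\delta_0^{1/2-k}$ sets of diameter $\le\delta_0r$, and \emph{thick} otherwise. In a limit of thick balls, $S_\infty\cap\bar B_1$ spans a $k$-flat. There are two cases.

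\smallskip\noindent
\emph{Case I. Some $T_{x_j}X$ does not split off $\R^k$.} Then all small balls are thin. By iteration, $S\cap B_r(b)$ is covered by $C(r/s)^{k-1/2}$ balls of radius $s\le r$.

\smallskip\noindent
\emph{Case II. Each $T_{x_j}X$ is a wedge,} that is, the product of $\R^k$ with a planar sector of angle $\le\pi$. Call the sheet \emph{sharp} if the angle is less than $\pi$. Some sheet is sharp. By Lemma \ref{fiber}, at most one is not.

\begin{lem}\label{peak}
In Case II, each sheet carries concave Lipschitz functions $\phi_0,\dots,\phi_N$ with
\begin{equation}\label{pk}
\max_l\big(\phi_l(b_j)-\phi_l(x)\big)\ge c\,|b_jx|\qquad(b\in S\text{ near }y_0,\ x\text{ near }x_j).
\end{equation}
On a sharp sheet one can take $N=k$, and then $p(b)=(\phi_1,\dots,\phi_k)(b_j)$ is a bi-Lipschitz embedding of $S$ into $\R^k$ near $y_0$. Moreover, there is a concave Lipschitz function $G$ near $p(y_0)$ such that $\phi_0(b_j)=G(p(b))$, and for each $p$ there is a point $\sigma(p)$ with $\phi_0(\sigma(p))\ge G(p)$ and $\phi_l(\sigma(p))\ge p_l$ for $l\ge1$.
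\end{lem}

\begin{proof}
Choose directions $\xi_l$ at $x_j$ with $\max_l\ip{\xi_l}v\ge4c|v|$ on $T_{x_j}X$. On a sharp sheet take $\xi_l=-e_l$ for $1\le l\le k$, and $\xi_0$ proportional to $e_1+\dots+e_k+e$. Here $e_l$ is an orthonormal basis of $\R^k$ and $e$ bisects the sector.

Take points $q$ on geodesics from $x_j$, close to $x_j$, whose directions form a fine net in $\Sigma_{x_j}$. Let $q_l$ be the one nearest in direction to $\xi_l$. Seen from $b_j$, the angles between these points can decrease only slightly, and $\Sigma_{b_j}\to\Sigma_{x_j}$ by Lemma \ref{generic}(b). A non-contracting self-map of a compact metric space is an onto isometry. Hence, if the net is fine enough, $\max_l\ip{\uparrow_{b_j}^{q_l}}v\ge3c|v|$ on $T_{b_j}X$ for all $b$ near $y_0$. By hinge comparison the functions $|q_l\,\cdot|$ satisfy \eqref{pk} with $2c$. By (F3) we can make them concave by adding a function with arbitrarily small Lipschitz constant.

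On a sharp sheet fix a small compact convex neighborhood $K$ of $x_j$ and put
$$G(p)=\max\{\phi_0(x):x\in K,\ \phi_l(x)\ge p_l\text{ for }l\ge1\}.$$
This function is concave. It is defined in a neighborhood of $p(y_0)$, because $\phi_1,\dots,\phi_k$ all increase in the direction $e_1+\dots+e_k$. So it is Lipschitz there. Now \eqref{pk} gives first $G(p(b))=\phi_0(b_j)$, and then $|b_jb'_j|\le C|p(b)-p(b')|$.
\end{proof}

Thus in both cases
\begin{equation}\label{cover}
S\cap B_r(b)\ \text{ is covered by }C(r/s)^k\text{ balls of radius }s\le r.
\end{equation}
Call $B_r(x)$ a \emph{Whitney ball} if $r\le c_0d(x)$. By (F4) we may choose $c_0$ so that $B_{10r}(x)$ then lies in an Alexandrov space contained in $U$.

\begin{lem}\label{PI}
Small balls near $y_0$ satisfy $cr^n\le\vol(B_r)\le Cr^n$ and a uniform weak $(1,1)$-Poincar\'e inequality.
\end{lem}

\begin{proof}
Whitney balls have these properties, so it suffices to treat balls centered at $b\in S$. By Lemma \ref{generic}(a), $f^{-1}(B_r(b))\subseteq\bigcup B_{2r}(b_j)$, which gives the volume bounds. Each $B_{2r}(b_j)$ satisfies the Poincar\'e inequality and contains an interior ball whose image is a Whitney ball of radius $cr$. In every limit gluing $T\setminus S_\infty$ is connected, since $S_\infty$ has codimension $\ge2$. By compactness, these $m$ Whitney balls are joined in $B_{Cr}(b)$ by boundedly many well overlapping Whitney balls of radius $cr$. Summing the Poincar\'e inequalities along the chains completes the proof.
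\end{proof}

Hence the Rellich theorem and the De Giorgi-Nash-Moser estimates are available near $y_0$ \cite{BB,St}. The Laplacian is always the one defined by the energy $\int|\nabla u|^2$, so the Neumann condition is understood on $\partial Y$ and on $\partial X$.

\section{Almost splitting with a power rate}

Throughout this section we are in Case II. Our goal is the following.

\begin{thm}\label{split}
There is $a=a(n)\in(0,1)$ with the following property. For every small $t$, and every $b\in S$ outside a set covered by $Ct^{a-k}$ balls of radius $t$, there is a harmonic map $z:B_{10t}(b)\to\R^k$ with
$$t^{-n}\int_{B_{10t}(b)}\sum_{i,l}\big|\ip{\nabla z_i}{\nabla z_l}-\delta_{il}\big|\le Ct^a.$$
\end{thm}

We first split each sheet separately (Lemmas \ref{lines} and \ref{most}). We then show that the splittings agree along the glued boundary (Lemma \ref{match}).

When working at a scale $t$, the letter $\eta$ stands for any bound $Ct^a$ with $a=a(n)>0$. It may change from line to line. The symbol $o(1)$ stands for a quantity tending to zero as $t\to0$ and $b\to y_0$. We say that a statement holds for \emph{most} $b$ if the exceptions are covered by $\eta t^{-k}$ balls of radius $t$. Since $S$ embeds in $\R^k$, we may combine $O(\log\frac1t)$ such statements made at scales between $t$ and a fixed power of $t$. The definition of thin balls gives, for any fixed small $a'>0$:
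\begin{equation}\label{thick}
\text{for most $b$, some ball $\bar B_r(b)$ with $r=\delta_0^i\in[t,t^{1-a'}]$ is thick.}
\end{equation}

Rescale so that $t$ becomes $1$. Let $M$ be a constant, large enough that the constructions below stay in balls of radius $M$. We say that sheet $j$ \emph{splits at $(b,t)$} if there is a map $z:B_M(b_j)\to\R^k$ with $z(b_j)=0$ such that:
\begin{itemize}
\item[(S1)] for each unit $v\in\R^k$ there is a function $g_v$ with $|\nabla g_v|=1+O(\eta)$ everywhere, such that $g_v-\ip vz$ is $\eta$-Lipschitz. It is a combination, with bounded nonnegative coefficients, of $k$ distance functions from points at distance $\ge1/\eta$; in particular it is $\eta$-concave;
\item[(S2)] $|b_jb'_j|\le|z(b'_j)|+\eta$ for all $b'\in S$ with $b'_j\in B_M(b_j)$.
\end{itemize}
Let $\Phi_v$ be the gradient flow of $g_{v/|v|}$ for time $|v|$, and put
$$D(x,x')=|xx'|^2-|z(x)-z(x')|^2,\qquad D_\partial(x,x')=d_\partial(x,x')^2-|z(x)-z(x')|^2.$$

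\begin{lem}\label{flow}
Assume {\rm(S1)}. Then $z$ is $(1+\eta)$-Lipschitz, and its velocity along any geodesic or boundary geodesic is constant up to $\eta$. Moreover $z(\Phi_vx)=z(x)+v+O(\eta)$, and $D$ and $D_\partial$ change by at most $\eta$ when one argument is moved by $\Phi_v$.
\end{lem}

\begin{proof}
The Lipschitz bound and the formula for $z(\Phi_vx)$ are immediate from (S1). The velocity is almost constant because both $g_v$ and $g_{-v}$ are $\eta$-concave along the curve.

Let $\gamma:[0,1]\to X$ be a path of constant speed $\ell$ from $x$ to $x'$. By \cite[Lemma 2.1.4]{Pet2}, the squared speed of $s\mapsto\Phi_{sv}(\gamma(s))$ is at most
$$\ell^2+2|v|\,(g_{v/|v|}\circ\gamma)'+|v|^2+\eta.$$
This path joins $x$ to $\Phi_vx'$, and lies in $\partial X$ if $\gamma$ does. Integrating gives $D(x,\Phi_vx')\le D(x,x')+\eta$, and the same for $D_\partial$. In particular $D(x',\Phi_{-v}\Phi_vx')\le\eta$, so $\Phi_{-v}\Phi_vx'$ is within $\eta$ of $x'$. The reverse inequalities follow.
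\end{proof}

Let $P=\{\Phi_v(b_j)\}\subset\partial X$, $h=\dist(\cdot,P)$ and $h_\partial=d_\partial(\cdot,P)$. By Lemma \ref{flow}, $h^2=D(\cdot,b_j)+O(\eta)$. So (S2) says that the preimage of $S$ lies within $\eta$ of $P$. Likewise
\begin{equation}\label{pyth}
d_\partial(w,x)^2=|z(w)-z(x)|^2+h_\partial(w)^2+O(\eta)\qquad(w,x\in\partial X,\ h(x)\le\eta).
\end{equation}

Let $\rho$ be a power of $t$ much larger than all these errors. At $b_j$ and at any scale $s\ge\rho$, Lemma \ref{generic}(b) shows that the sheet is $o(1)$-close to a wedge. Under this approximation $P$ is close to a $k$-flat of vertices, and $z$ to the projection onto it. The maps $\Phi_v$ carry this picture to every point of $P$. So, if the sheet splits, the boundary points with $h\ge\rho$ are flat (by volume convergence and Bishop-Gromov), lie over $U$, and satisfy $h_\partial=(1+o(1))h$. The $k$-flat divides the boundary of the wedge into two halves. Label these continuously in $v$ and $s$. This divides $\partial X\cap\{h\ge\rho\}$ into two disjoint relatively closed sets, which we call the \emph{faces} of the sheet.

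The next lemma produces splittings from the functions of Lemma \ref{peak}. It is stated in the original metric.

\begin{lem}\label{lines}
Let $b\in S$, let $L$ be small, and let $\vartheta\le L^{a}$ for some $a=a(n)>0$. Let $A_0,\dots,A_N$ be affine functions on $\R^k$ with $c|v|\le\max_l|dA_l(v)|\le C|v|$. Suppose that
\begin{itemize}
\item[(i)] for each $|p|\le L$ there is a point $\sigma(p)$ of sheet $j$ with $\phi_l(\sigma(p))\ge A_l(p)-C\vartheta L$ for all $l$;
\item[(ii)] for each $b'\in S\cap B_L(b)$ there is $p(b')$ with $|p(b')|\le C|bb'|+C\vartheta L$ and $\phi_l(b'_j)\le A_l(p(b'))+C\vartheta L$ for all $l$.
\end{itemize}
Then sheet $j$ splits at $(b,t)$ for every $t\in[\vartheta^{1/2}L,\vartheta^{1/4}L]$.
\end{lem}

\begin{proof}
Let $a_i^\pm=\sigma(\pm Le_i)$, and let $\gamma_i:[-L,L]\to X$ be a shortest path from $a_i^-$ to $a_i^+$, of constant speed $\nu_i$. By concavity,
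\begin{equation}\label{online}
\phi_l(\gamma_i(s))\ge A_l(se_i)-C\vartheta L.
\end{equation}
So \eqref{pk} gives $|b_j\gamma_i(0)|\le C\vartheta L$ and $\nu_i\le C$. Also $\nu_i\ge c$, since some $\phi_l$ exceeds $\phi_l(b_j)+cL/2$ at an end of $\gamma_i$.

Put $s=\vartheta^{1/8}L$. At any $x\in B_{2s}(b_j)$, any directions $u_i^\pm$ to $a_i^\pm$ make an angle $\ge\pi-\eta$. Hence $\ip{u_i^+}\xi=-\ip{u_i^-}\xi+O(\eta)$ for all $\xi\in\Sigma_x$. Thus $|a_i^+\cdot|+|a_i^-\cdot|$ is $\eta$-Lipschitz. Both summands are $C/L$-concave, so $\beta_i=|a_i^-\cdot|-|a_i^-b_j|$ has constant derivative, up to $\eta$, along each geodesic in this ball.

For $x\in B_{Ct}(b_j)$, let $x^s$ be the point at distance $s$ from $x$ on a shortest path to $a_l^+$. Seen from $b_j$, both $x^s$ and $b_j^s$ make an angle $\ge\pi-\eta$ with $a_l^-$. So $|x^sb_j^s|\le\eta s$ by hinge comparison. As $\ip{u_i^+}{u_l^+}=(\beta_i(x^s)-\beta_i(x))/s+O(\eta)$, there is a constant symmetric matrix $\Gamma$, with $\Gamma_{ii}=1$, such that
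$$\ip{u_i^{\varepsilon}}{u_l^{\varepsilon'}}=\varepsilon\varepsilon'\,\Gamma_{il}+O(\eta)\quad\text{on }B_{Ct}(b_j),\qquad\varepsilon,\varepsilon'=\pm.$$

We claim that $\Gamma\ge c$. At $b_j$, concavity gives $\nu_i\ip{\nabla\phi_l}{u_i^\pm}\ge\pm dA_l(e_i)-\eta$. Given a unit $v$, change its sign if necessary and choose $l$ with $dA_l(v)\ge c$. By (F2),
$$c-\eta\le-\sum_i|v_i|\nu_i\ip{\nabla\phi_l}{u_i^{-\sgn v_i}}\le C\Big(\sum_{i,i'}v_i\nu_i\,v_{i'}\nu_{i'}\,\Gamma_{ii'}+\eta\Big)^{1/2},$$
which proves the claim.

Put $z=\Gamma^{-1/2}\beta$. For a unit $v$, put $\alpha=\Gamma^{-1/2}v$ and $g_v=\sum|\alpha_i|\,|a_i^{-\sgn\alpha_i}\cdot|$. Then $g_v-\ip vz$ is $\eta$-Lipschitz, and $|\nabla g_v|\le1+\eta$ by (F2). Moreover
$$1-\eta\le\sum|\alpha_i|\,dg_v(u_i^{\sgn\alpha_i})\le\sum|\alpha_i|\ip{\nabla g_v}{u_i^{\sgn\alpha_i}}\le dg_v(\nabla g_v)+\eta=|\nabla g_v|^2+\eta.$$
This proves (S1) on $B_{Ct}(b_j)$ for any fixed $C$.

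Now rescale $t$ to $1$. The function $\beta_i=\ip{\Gamma^{1/2}e_i}z$ grows at unit rate along $\gamma_i$, and $|\Gamma^{1/2}e_i|=1$. So the bounded part of $\gamma_i$ lies within $\eta$ of $P$. A shortest path with ends within $\eta$ of $P$ also lies within $\eta$ of $P$, since $z$ changes along it by its length, up to $\eta$. Given $b'$, form an equally weighted combination $x$ of the $k$ points $\gamma_i(kp_i(b'))$ by $k-1$ successive geodesic interpolations. Then $h(x)\le\eta$. By \eqref{online}, concavity and (ii), $\phi_l(x)\ge\phi_l(b_j')-C\vartheta L$ in the original metric. So \eqref{pk} puts $b'_j$ within $\eta$ of $x$ after rescaling, and (S2) follows.
\end{proof}

We will verify the hypotheses with the following fact. Let $G$ be concave and $C$-Lipschitz on a ball of radius $r$ in $\R^k$, and let $L\ll r$. Then, on the concentric half ball,
\begin{equation}\label{convex}
\begin{gathered}
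\text{$G$ is within $\vartheta L$ of an affine function on $B_{CL}(p)$,}\\
\text{except for $p$ in $C\vartheta^{-1}(r/L)^{k-1}$ balls of radius $L$.}
\end{gathered}
\end{equation}
Indeed, the measure $|D^2G|$ has mass $\le Cr^{k-1}$. By the Poincar\'e inequality and concavity, the deviation from an affine function is at most $CL^{2-k}|D^2G|(B_{2CL}(p))$.

Next we describe the gluing in a thick ball, rescaled to radius $1$. It is $o(1)$-close to a limit \eqref{product} in which $F'$ maps planar sectors onto a two-dimensional Alexandrov cone. Each boundary ray of a sector is either identified with exactly one other ray or mapped into the boundary. Call the corresponding faces \emph{paired} or \emph{free}. All sheets are connected through paired faces. If a sheet splits at this scale, then by (S2) its set $P$ is close to the factor $\R^k$ in \eqref{product}.

Paired faces are actually glued away from this factor. To see this, let $v,v'$ be identified points of two open faces of the limit. The images of small closed neighborhoods of $v$ and $v'$ in $X$ cover a short path of $Y$ joining them, so these images intersect. This gives partners near $v,v'$. Following partner paths, we see that every boundary point near a given compact part of the first open face has a partner, close to the corresponding point of the second.

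\begin{lem}\label{most}
For every small $t$ and most $b$, all sheets split at $(b,t)$.
\end{lem}

\begin{proof}
For a sharp sheet, apply \eqref{convex} to the function $G$ of Lemma \ref{peak}, with $r$ fixed, $L=t^{8/9}$ and $\vartheta=L^{1/2}$. For most $b$, Lemma \ref{lines} applies after translating $p(b)$ to $0$. Here $A_0$ approximates $G$, and $A_1,\dots,A_k$ are the coordinate functions.

Suppose that sheet $m$ is not sharp, so that all its boundary points are flat. Let $\bar B_r(b)$ be a thick ball at which the sharp sheets split, and rescale $r$ to $1$, together with the $\phi_l$. Some face of a sharp sheet, say sheet $1$, is paired with sheet $m$. Partner paths of paths in this face never stop. Follow a $d_\partial$-shortest path from a glued point towards $P$, and then a flow $\Phi_v$, to reach a point $x_0$ with $h(x_0)=3\rho+O(\eta)$ and $z(x_0)=O(\eta)$. For $|v|\le10$, let $\sigma(v)$ be the partner of $\Phi_vx_0$.

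By Lemma \ref{flow}, a $d_\partial$-shortest path from $\Phi_vx_0$ to $\Phi_{v'}x_0$ has length $\le|v-v'|+\eta$. So it stays within $\eta\ll\rho$ of $s\mapsto\Phi_{(1-s)v+sv'}x_0$, and thus in the face. Its partner is a boundary geodesic of sheet $m$, along which the functions $\phi_l$ of that sheet are concave. Hence $\phi_l\circ\sigma$ is concave up to an error $C\rho$. By Carath\'eodory's theorem it is within $C\rho$ of its concave envelope $G_l$. The envelope has bounded oscillation, so it is $C$-Lipschitz on $B_8(0)$.

For $b'\in S\cap B_2(b)$ put $p(b')=z(b'_1)$. By Lemma \ref{generic}(a),
$$|\sigma(v)b'_m|=(1+o(1))|v-p(b')|+O(\rho).$$
Thus $\phi_l(b'_m)=G_l(p(b'))+O(\rho)$, and by \eqref{pk},
$$\max_l\big(G_l(p(b'))-G_l(v)\big)\ge c|v-p(b')|-C\rho.$$
Return to the original metric. Let $\lambda\ge\rho$ be a power of $r$, and put $L=\lambda^{1/2}r$, $\vartheta=\lambda^{1/4}$. By \eqref{convex} and Lemma \ref{lines}, sheet $m$ splits at $(b',t)$ for all $t\in[\lambda^{5/8}r,\lambda^{9/16}r]$ and all $b'\in S\cap\bar B_r(b)$ outside $C\vartheta(r/L)^k$ balls of radius $L$.

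Given $t$, choose $r_0$ with $t=\lambda^{9/16}r_0$, where $\lambda=r_0^{a_1}$ and $a_1=a_1(n)$ is small. By \eqref{thick}, most $b$ are centers of a ball as above with $r=\delta_0^i\in[r_0,\lambda^{-1/32}r_0]$. For these $r$, the interval above contains $t$. For each such $r$, apply the preceding paragraph to a maximal $r$-separated set of these centers. The lemma follows.
\end{proof}

\begin{lem}\label{match}
Suppose that $\bar B_t(b)$ is thick and all sheets split at $(b,t)$. Rescale $t$ to $1$. After composing the splitting maps with orthogonal maps and replacing $\rho$ by a larger power of $t$, the following holds. On $B_{30}(b_j)$, no point of a free face is glued to another point, and each point $x$ of a paired face has a partner $x'$ with $|z(x)-z(x')|\le\rho$.
\end{lem}

\begin{proof}
Call $w\in\partial X$ \emph{outer} if $|z(w)|\le50$ and $1000\le h(w)\le2000$. Consider two paired faces, in sheets $j,j'$ (possibly equal), with splitting maps $z,z'$. Each outer point $w$ of the first has a partner $w'$.

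\emph{Step 1. For $b'\in S\cap\bar B_1(b)$ we have $d_\partial(w,b'_j)=d_\partial(w',b'_{j'})+O(\rho)$.}

Let $\gamma:[0,\ell]\to\partial X$ be a unit speed shortest path from $b'_j$ to $w$. By Lemma \ref{generic}(b) and (F1), $|b'_j\gamma(s)|=(1+o(1))s$. The velocity of $z\circ\gamma$ has norm $\le1/10$. So $h(\gamma(s))\ge s/2$ for $s\ge2\rho$.

Follow the partner path $\bar\gamma$ from $w'$ as $s$ decreases. On $[\ell/2,\ell]$ it is close to its counterpart in the limit gluing. Hence, by Lemma \ref{flow}, the velocity of $z'\circ\bar\gamma$ has norm $\le1/10+o(1)$ wherever $\bar\gamma$ is defined. By Lemma \ref{generic}(a), $|b'_{j'}\bar\gamma(s)|=(1+o(1))s$. So on each interval $[s,2s]$, the unit speed curve $\bar\gamma$ is $o(s)$-close to a radial segment of the wedge. It follows that $|z'(\bar\gamma(s))-z'(b'_{j'})|\le s/5$, and so $h(\bar\gamma(s))\ge s/2$ for $s\ge2\rho$. Thus $\bar\gamma$ stays in its face and continues down to $s=2\rho$. This gives $d_\partial(w',b'_{j'})\le\ell+C\rho$. The reverse inequality is symmetric.

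\emph{Step 2. The splittings agree at outer points.}

Absorb $\rho$ into $\eta$. By Step 1 and \eqref{pyth},
\begin{equation}\label{two}
|z(w)-z(b'_j)|^2+h_\partial(w)^2=|z'(w')-z'(b'_{j'})|^2+h_\partial(w')^2+O(\eta).
\end{equation}
By thickness there are $b^1,\dots,b^k\in S\cap\bar B_1(b)$ whose images form a uniformly independent basis of $\R^k$ in every sheet. Write $\zeta_i=z(b^i_j)$ and $\zeta_i'=z'(b^i_{j'})$. Subtracting the case $b'=b$ of \eqref{two} gives
$$2\ip{z'(w')}{\zeta_i'}-2\ip{z(w)}{\zeta_i}=|\zeta_i'|^2-|\zeta_i|^2+O(\eta).$$
Hence $z'(w')=Az(w)+\omega+O(\eta)$, where $A^T\zeta_i'=\zeta_i$ and $2\ip\omega{\zeta_i'}=|\zeta_i'|^2-|\zeta_i|^2$.

The path $s\mapsto\Phi_{sv}w$ and its partner have the same length, so $|Av|\le1+\eta$ for unit $v$. Exchanging the two faces gives the same bound for $A^{-1}$. Thus $A$ is within $\eta$ of an orthogonal map, $\zeta_i'=A\zeta_i+O(\eta)$ and $\omega=O(\eta)$. Since the sheets are connected through paired faces, we can make the bases $(\zeta_i)$ of all sheets agree up to $\eta$ by orthogonal maps. Then every $A$ is within $\eta$ of the identity. Using \eqref{two} again,
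\begin{equation}\label{outer}
z'(w')=z(w)+O(\eta),\qquad h_\partial(w')=h_\partial(w)+O(\eta).
\end{equation}

\emph{Step 3. Propagation towards $P$.}

Choose the new $\rho$ much larger than all previous errors. Let $x\in B_{30}(b_j)$ lie in a face, with $h(x)\ge\rho$. Choose $w$ in the same face with $z(w)=z(x)+O(\eta)$ and $h(w)$ close to $1500$. By \eqref{pyth} and Lemma \ref{flow}, $z$ is constant up to $\eta$ along a $d_\partial$-shortest path from $w$ to $P$. The point of this path with $h_\partial=h_\partial(x)$ lies in the same face as $x$. By the wedge picture at scale $h_\partial(x)$, it is within $o(1)h_\partial(x)$ of $x$. Therefore
$$d_\partial(w,x)\le h_\partial(w)-\rho/2.$$

Suppose that the face is paired. By \eqref{outer}, a $d_\partial$-shortest path from $w$ to $x$ and its partner both stay in $\{h_\partial\ge\rho/4\}$. So the partner continues to the end. Along this pair of paths $z-z'$ has constant velocity up to $\eta$, and it is $O(\eta)$ on an initial segment of length $1$. Hence $|z(x)-z'(x')|\le\eta\le\rho$.

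Suppose that the face is free. It lies over $U$, where $\partial Y$ is defined and closed. By convergence of boundaries, $f(w_0)\in\partial Y$ for some outer point $w_0$ of the face. A flat point over $\partial Y$ is glued to no other point, since $Y$ has density $\le1/2$ there. Near such a point $f^{-1}$ embeds the $(n-1)$-manifold $\partial Y$ into the $(n-1)$-manifold $\partial X$. By invariance of domain, the set of points over $\partial Y$ is open as well as closed in the face. We have joined $x$ to an outer point, and hence to $w_0$, so $f(x)\in\partial Y$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{split}]
We first construct a harmonic map on a ball as in Lemma \ref{match}, rescaled to radius $1$. Let $N$ be the image under $f$ of the sets $\{h\le2\rho\}\cap\bar B_{25}(b_j)$. For $s\ge\rho$, its $s$-neighborhood $N_s$ is covered by $Cs^{-k}$ balls of radius $Cs$. So $\vol(N_s)\le Cs^2$.

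Consider the map $\frac12(z(x')-z(x))$ on paired faces, and $0$ on free faces. Multiply it by a cutoff which is supported in $\{h\ge\rho\}\cap B_{30}(b_j)$ and equals $1$ on $\{h\ge2\rho\}\cap B_{25}(b_j)$. By Lemmas \ref{GL} and \ref{match}, the result is $C$-Lipschitz on $\partial X$ and bounded by $\rho$. Extend it to a $C$-Lipschitz map supported in the $\rho$-neighborhood of $\partial X$, a set of volume $\le C\rho$ \cite{LiN}. Add the extension to $z$. The sum takes equal values at glued points, so it descends to a locally $C$-Lipschitz map $\bar z$ on $B_{20}(b)\setminus N$.

Next we fill in $N$. Let $\chi$ be a $\rho^{-1}$-Lipschitz cutoff equal to $0$ on $N_\rho$ and to $1$ off $N_{2\rho}$. Put $\lambda=\rho^{1/n}$. On any ball of radius $C\lambda$,
$$\int|\nabla(\chi\bar z)|\le C\lambda^n+C\rho\le C\lambda^n.$$
By Lemma \ref{PI}, the averages of $\chi\bar z$ over neighboring $\lambda$-balls differ by at most $C\lambda$. Combining these averages by a partition of unity at scale $\lambda$ gives a $C$-Lipschitz map, which is within $C\lambda$ of $\bar z$ off $N_\lambda$. Interpolate between the two maps on $N_{2\lambda}\setminus N_\lambda$. We obtain a $C$-Lipschitz map $\hat z$ on $B_{15}(b)$ such that $\hat z\circ f=z$ outside a set of volume $\le\eta$.

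By Laplacian comparison on $X$, $\Delta g_v\le\eta$. Test this for $\pm v$ against the positive and negative parts of $\psi\circ f$. This gives
$$\Big|\int\ip{\nabla\hat z_i}{\nabla\psi}\Big|\le\eta\|\nabla\psi\|_2\qquad\text{for all }\psi\in W_0^{1,2}(B_{10}(b)).$$
So the harmonic map with the boundary values of $\hat z$ on $B_{10}(b)$ is $\eta$-close to $\hat z$ in $W^{1,2}$. By (S1) and polarization, $\ip{\nabla z_i}{\nabla z_l}=\delta_{il}+O(\eta)$ almost everywhere. This proves the required estimate on such a ball.

By \eqref{thick} and Lemma \ref{most}, most $b$ are centers of such a ball with radius in $[t,t^{1-a'}]$. Restricting to $B_{10t}(b)$ costs a factor $t^{-na'}$, which is harmless if $a'=a'(n)$ is small.
\end{proof}

\section{Gradient estimate across the singular set}

The purpose of this section is to prove the following theorem, in both Case I and Case II.

\begin{thm}\label{grad}
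If $\Delta u=\tau^2u$ on an open set near $y_0$, then $|\nabla u|^2\in L^\infty_{loc}\cap W^{1,2}_{loc}$.
\end{thm}

Alexandrov spaces are non-collapsed $\mathrm{RCD}((n-1)\kappa,n)$ spaces \cite{Pet3,ZZ}. So the following hold on Whitney balls, with uniform constants. If $\Delta u$ is bounded, then
$$\sup_{B_r}|\nabla u|\le C\big(r^{-1}\osc_{B_{2r}}u+r\|\Delta u\|_\infty\big)$$
by \cite{Ji}. The Hessian of $u$ is in $L^2_{loc}$, obeys the product rule, and has trace $\Delta u$ \cite{Gi,Ha}. If also $\Delta u\in W^{1,2}$, then weakly \cite{Gi}
\begin{equation}\label{bochner}
\tfrac12\Delta|\nabla u|^2\ge|\Hess u|^2+\ip{\nabla u}{\nabla\Delta u}+(n-1)\kappa|\nabla u|^2.
\end{equation}
There are cutoff functions with $r|\nabla\chi|+r^2|\Delta\chi|\le C$ \cite{MN}, and solutions of Poisson equations are stable under convergence of the spaces \cite{AH}.

Let $\chi_L$ equal $0$ where $d\le e^{-2L}$, equal $1$ where $d\ge e^{-L}$, and be linear in $\log d$ in between. By \eqref{cover} and Lemma \ref{PI},
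\begin{equation}\label{cap}
\vol\{d\le s\}\le Cs^2,\qquad\int|\nabla\chi_L|^2\le C/L.
\end{equation}
So $S$ has zero capacity, and so does each of its limits $S_\infty$.

\begin{lem}\label{growth}
Let $\epsilon>0$. For $b\in S$ close enough to $y_0$ and $s\le r$ small,
$$\osc_{B_s(b)}u\le C(s/r)^{1-\epsilon}\big(\osc_{B_r(b)}u+r^2\|\Delta u\|_\infty\big).$$
For each fixed $b\in S$ near $y_0$ this holds for every $\epsilon>0$, with $C$ depending on $b$ and $\epsilon$.
\end{lem}

\begin{proof}
Blow up along $b_i\to y_0$ and $r_i\to0$, or at a fixed $b$. The limit $T$ is nonnegatively curved. Consider functions on the unit balls with oscillation $\le1$ and Laplacians tending to zero uniformly. They are uniformly H\"older by Lemma \ref{PI}. After subtracting constants they subconverge to a bounded function which is harmonic off $S_\infty$, and hence across it. Its oscillation on $B_\delta$ is at most $C(n)\delta$. Choose $\delta$ with $2C(n)\delta\le\delta^{1-\epsilon}$. We conclude by contradiction that
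$$\osc_{B_{\delta r}(b)}u\le\delta^{1-\epsilon}\osc_{B_r(b)}u+Cr^2\|\Delta u\|_\infty$$
for $b$ close to $y_0$, or for the fixed $b$, and small $r$. Now iterate.
\end{proof}

Fix $\epsilon=\epsilon(n)$ much smaller than the exponent $a$ of Theorem \ref{split}. Let $u$ be as in Theorem \ref{grad} and put $H=\Hess u$. We work on compact subsets of its domain and allow constants to depend on $u$. Lemma \ref{growth} and \eqref{bochner} give
\begin{equation}\label{crude}
|\nabla u|\le Cd^{-\epsilon},\qquad\int_{Q}|H|^2\le Cs^{k-2\epsilon}
\end{equation}
for a Whitney ball $Q$ of radius comparable to $s$ on which $d$ is comparable to $s$. The failure of $\log|\nabla u|$ to be subharmonic is measured by
$$\mu=\big(2\|H\|_{op}^2-|H|^2\big)_+\le|H|^2.$$

\begin{lem}\label{mu}
The function $\mu$ is locally integrable.
\end{lem}

\begin{proof}
It suffices to bound the integral of $\mu$ over the shell $\{s\le d\le2s\}$ by a positive power of $s$. In Case I, \eqref{crude} gives the bound $Cs^{1/2-2\epsilon}$.

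In Case II choose $t$ so that $s=\lambda t$, where $\rho=t^{a/4}$ and $\lambda=\rho^{1/(n+1)}$. Put $\Lambda=t^{-2\epsilon}$. By \eqref{cover} and \eqref{crude}, the part of the shell near the exceptional set of Theorem \ref{split} contributes at most $C\Lambda^2t^a$. The rest is covered by $Ct^{-k}$ balls $B_{3t/2}(b)$ for which the theorem provides a harmonic map $z$. Rescale such a ball by $1/t$, and divide $u$ and $z$ by $t$.

Let $\mathcal G$ be the Gram matrix of the $\nabla z_i$. On $\Omega=B_5(b)\cap\{d\ge\rho\}$ we have
\begin{equation}\label{hessz}
|\nabla u|+|\nabla z|\le C\Lambda,\qquad|\Delta u|\le Ct,\qquad\int_\Omega|\Hess z|^2\le C\rho^{-2}\int|\mathcal G-I|+Ct^2\le C\rho^2.
\end{equation}
The last estimate follows by testing \eqref{bochner} for $z_i$ with cutoffs on Whitney balls of radius $c\rho$, using $\Delta|\nabla z_i|^2=\Delta(|\nabla z_i|^2-1)$.

Let $Q$ be a Whitney ball of radius $c\lambda$ centered in the shell, and put $q=\ip{\nabla u}{\nabla z_i}$. We claim that for some constant $q_0$,
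\begin{equation}\label{oscq}
\int_{2Q}|q-q_0|\le C\Lambda^3\lambda^{n+1/2}.
\end{equation}
Take $\psi$ supported in $2Q$ with $|\psi|\le1$ and $\int\psi=0$. Solve $\Delta\varphi=\psi$ with $\varphi\in W_0^{1,2}(B_5(b))$. Then $|\varphi|\le C$, and $|\nabla\varphi|\le C\Lambda$ on $\Omega\cap B_4(b)$.

The function $\varphi$ is small away from $Q$. Indeed, let $\tilde\psi$ have unit $L^2$ norm and vanish on $B_{5/2}(b)$, and let $\tilde\varphi$ be the corresponding solution. It is harmonic on $B_{5/2}(b)$, so $\osc_{2Q}\tilde\varphi\le C\lambda^{1/2}$ by Lemma \ref{growth}. Hence $|\int\varphi\tilde\psi|=|\int\psi\tilde\varphi|\le C\lambda^{n+1/2}$. By Caccioppoli's inequality,
$$\|\nabla\varphi\|_{L^2(B_4(b)\setminus B_3(b))}\le C\lambda^{n+1/2}.$$

For $V=\chi\nabla z_i$, with $\chi$ Lipschitz and compactly supported in $U\cap B_5(b)$, integration by parts gives
\begin{multline}\label{inner}
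\int\ip{\nabla u}V\Delta\varphi+\ip{\nabla\varphi}V\Delta u\\
=\int\ip{\nabla u}{\nabla\varphi}\dv V-\nabla V(\nabla u,\nabla\varphi)-\nabla V(\nabla\varphi,\nabla u).
\end{multline}
Let $\chi$ be the product of a cutoff between $B_3(b)$ and $B_4(b)$ and a cutoff between $\{d\le\rho\}$ and $\{d\ge2\rho\}$. The first term on the left is $\int q\psi$. The derivative of the first cutoff contributes at most $C\Lambda^2\lambda^{n+1/2}$. That of the second contributes at most $C\Lambda^3\rho^{-1}\rho^2$. By \eqref{hessz}, the terms containing $\Hess z$ or $\Delta u$ contribute at most $C\Lambda^2\rho$. Since $\rho=\lambda^{n+1}$, \eqref{oscq} follows by duality.

For $\varphi$ compactly supported in $2Q$, \eqref{inner} says that
$$\Delta q=\dv\big(2\Hess z_i(\nabla u)+\Delta u\,\nabla z_i\big).$$
Also $|q|\le C\Lambda^2$ and $\nabla q=H\nabla z_i+\Hess z_i(\nabla u)$. So Caccioppoli's inequality and \eqref{oscq} yield
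\begin{equation}\label{tangential}
\int_Q|H\nabla z_i|^2\le C\Lambda^5\lambda^{k+1/2}.
\end{equation}

Order the eigenvalues of $H$ so that $|h_1|\ge\dots\ge|h_n|$, and put $E=\sum_i|H\nabla z_i|+|\Delta u|$. Where $|\mathcal G-I|\le1/2$, the min-max principle for $H^2$ gives $|h_3|\le CE$. Taking the trace, $|h_1+h_2|\le CE$. At such points
$$\mu\le h_1^2-h_2^2\le C|H|E.$$
For the remaining points let $\omega=\min\{1,2|\mathcal G-I|\}$. Testing \eqref{bochner} with the square of $\omega$ times a cutoff gives
$$\int_Q\omega^2|H|^2\le C\Lambda^2\int_{2Q}\big(|\nabla\omega|^2+\lambda^{-2}\omega^2\big)\le C\Lambda^4\rho^2.$$
Together with \eqref{crude} and \eqref{tangential}, this shows $\int_Q\mu\le C\Lambda^4\lambda^{k+1/4}$.

Sum over the $C\lambda^{-k}$ balls $Q$, scale back, and sum over the $Ct^{-k}$ centers $b$. The integral over the shell is at most $C(\Lambda^4\lambda^{1/4}+\Lambda^2t^a)$. By the choice of $\epsilon$, this is bounded by a positive power of $s$.
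\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{grad}]
Put $W=1+|\nabla u|^2$ and $v=\log W$. Since $|\nabla W|^2\le4\|H\|_{op}^2W$, \eqref{bochner} gives
\begin{equation}\label{log}
\Delta v\ge-2\mu/W-C\quad\text{on }U.
\end{equation}

We first show that
\begin{equation}\label{littleo}
s^{-2}\int_{\{s\le d\le2s\}}v^2=o(\log^2s)\quad\text{as }s\to0.
\end{equation}
By \eqref{crude}, $v\le C|\log s|$ on the shell, which suffices in Case I. In Case II fix $\delta>0$, and let $S'$ be the compact part of $S$ under consideration. By the second assertion of Lemma \ref{growth}, $S'$ is the increasing union of the compact sets
$$S_l=\{b\in S':\osc_{B_r(b)}u\le l\,r^{1-\delta}\text{ for all }r\le1/l\}.$$
Choose $l$ so that $p(S'\setminus S_l)\subset\R^k$ has measure less than $\delta$. Within $10s$ of $S_l$ we have $v\le2\delta|\log s|+C_l$ on the shell. Since $p$ is bi-Lipschitz and $S'$ is compact, the rest of the shell is covered by $C\delta s^{-k}$ balls of radius $Cs$ when $s$ is small. As $\delta$ is arbitrary, \eqref{littleo} follows.

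Let $\zeta$ be a Lipschitz cutoff. Test \eqref{log} with $\zeta^2\chi_L^2v$. By Lemma \ref{mu} and \eqref{littleo},
$$\int\zeta^2\chi_L^2|\nabla v|^2\le4\int v^2|\nabla(\zeta\chi_L)|^2+C=o(L).$$
With \eqref{cap} this gives $\int\zeta^2\chi_L|\nabla v||\nabla\chi_L|\to0$ as $L\to\infty$. Now test \eqref{log} with $\zeta^2\chi_L^2\min\{W,A\}$, and let first $L\to\infty$ and then $A\to\infty$. We obtain
$$\int\zeta^2\frac{|\nabla W|^2}W\le2\int\zeta|\nabla\zeta||\nabla W|+\int\zeta^2(2\mu+CW).$$
The right side is finite, because by \eqref{crude} the integral of $|\nabla W|$ over a shell is at most $Cs^{1-2\epsilon}$.

Since $S$ has zero capacity, $\sqrt W\in W^{1,2}_{loc}$ across $S$. For the same reason, the inequality $\Delta\sqrt W\ge-C\sqrt W$, valid on $U$ by \eqref{bochner}, extends across $S$. Moser iteration shows that $W$ is locally bounded, and the theorem follows.
\end{proof}

\section{Laplacian comparison and globalization}

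Let $B=B_R(y_0)$ be a small ball on which the preceding results hold. Take $p\in U\cap B_{R/100}(y_0)$ and a small $r_0$ with $B_{4r_0}(p)\subset U$, and write $d_p=|p\,\cdot|$. We bound $\Delta d_p$ by a logarithmic transform, in the manner of Varadhan and Li-Yau, and deduce that almost every geodesic from $p$ avoids $S$.

\begin{lem}\label{lap}
There is $C=C(p,r_0)$ such that $\Delta d_p\le C$ weakly on $\{2r_0<d_p<R/4\}$.
\end{lem}

\begin{proof}
Let $K=\bar B_{r_0}(p)$ and $d_K=\dist(\cdot,K)$. Let $\varphi$ minimize $\int|\nabla\varphi|^2+\tau^2\varphi^2$ among functions in $W^{1,2}_0(B)$ with $\varphi\ge1$ on $K$. Then $0<\varphi\le1$ and $\Delta\varphi\le\tau^2\varphi$, with equality off $K$. Put $u=-\tau^{-1}\log\varphi$.

We claim that $u\to d_K$ on $B_{R/2}(p)$ as $\tau\to\infty$. Testing with $\zeta^2/\varphi$ gives
$$\int\zeta^2|\nabla u|^2\le\int\zeta^2+2\tau^{-1}\int\zeta|\nabla\zeta||\nabla u|.$$
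So $u$ subconverges weakly in $W^{1,2}_{loc}$ and almost everywhere to some $u_\infty$, with $|\nabla u_\infty|\le1$ and $u_\infty=0$ on $K$. By Lemma \ref{PI}, $u_\infty$ is continuous. It is locally $1$-Lipschitz on $X$, and hence for the quotient metric. So $u_\infty\le d_K$. For $\alpha<1$ put $\xi=e^{\alpha\tau d_K}-1$ and test the equation with $\varphi\xi^2$. This gives $\|\varphi\xi\|_2\le\alpha\|\varphi(\xi+1)\|_2$. Hence $\|e^{\tau(\alpha d_K-u)}\|_2$ is bounded independently of $\tau$, and $u_\infty\ge\alpha d_K$. The claim follows.

Off $K$, the function $J=\Delta u=\tau(|\nabla u|^2-1)$ belongs to $L^\infty_{loc}\cap W^{1,2}_{loc}$ by Theorem \ref{grad}. By \eqref{bochner},
$$\frac1{2\tau}\Delta J\ge\frac{J^2}n+\ip{\nabla u}{\nabla J}-C|\nabla u|^2$$
on $U$, and by \eqref{cap} this holds across $S$. Let $\zeta$ be a cutoff supported in $B_{R/2}(p)\setminus K$ and equal to $1$ on the annulus in the statement. Test with $\zeta^{2l+4}J_+^l$, where $\tau\ge l\ge2n$. The drift term equals
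$$-\frac1{l+1}\int J_+^{l+1}\big(\zeta^{2l+4}J+\ip{\nabla u}{\nabla\zeta^{2l+4}}\big).$$
Using $|\nabla u|^2\le1+J_+$, we find that $I=\zeta^2J_+$ satisfies
$$\int I^{l+2}\le C\int\big(I^{l+3/2}+I^l\big),$$
with $C$ independent of $l$ and $\tau$. Hence $\|I\|_{l+2}\le C$. Let $\tau\to\infty$ and then $l\to\infty$.
\end{proof}

\begin{lem}\label{avoid}
Almost every $x\in B_{R/5}(p)$ is joined to $p$ by a shortest path contained in $U$.
\end{lem}

\begin{proof}
For small $r$, take a continuous $w$ with $0\le w\le1/r$, equal to $1/r$ on $\{d\le r\}$ and to $0$ on $\{d\ge2r\}$. By \eqref{cap}, $\int_Bw\le Cr$. Let $d^\delta$ be the distance from $p$ for the length element $(1+\delta w)\,ds$, and put $\psi=(d^\delta-d_p)/\delta\ge0$. Then $\psi=0$ on $B_{3r_0}(p)$. Since $|\nabla d_p|=1$ and $|\nabla d^\delta|\le1+\delta w$, we have $\ip{\nabla d_p}{\nabla\psi}\le w$ almost everywhere. Testing Lemma \ref{lap} with $\psi\,(R/5-d_p)_+e^{-Cd_p}$ gives
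$$\int_{B_{R/5}(p)}\psi\,e^{-Cd_p}\le R\int_Bw\le Cr.$$
If every shortest path from $p$ to $x$ meets $S$, then $w$ has integral $\ge1$ along each of them. By compactness, $\liminf_{\delta\to0}\psi(x)\ge1$. By Fatou's lemma these $x$ form a set of volume $\le Cr$. Let $r\to0$.
\end{proof}

The last step is a local form of the globalization arguments of \cite{Pet4,Li2}.

\begin{proof}[\bf Proof of Theorem A]
If $Y\in\Alex^n(\kappa)$, then (P) holds by Theorem \ref{LV} and (T) by \cite{BGP}. Conversely, assume (P) and (T), suppose that $S\ne\varnothing$, and keep the notation above.

Let $\sigma\subset U$ be a shortest path near $y_0$. Apply Lemma \ref{avoid} at each point of $\sigma$. The pairs joined by a shortest path in $U$ form a $\sigma$-compact set, so Fubini's theorem applies. Thus almost every $p$ near $y_0$ is joined within $U$ to $\sigma(s)$ for almost every $s$. Fix such a $p\notin\sigma$.

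For these $s$ and any $\kappa'<\kappa$, hinge comparison with curvature $\kappa'$ holds at $\sigma(s)$ for $[\sigma(s)p]$ and short enough subsegments of $\sigma$. This is proved in \cite[\S3]{Pet4}, using only that $[\sigma(s)p]$ is covered by open sets in which comparison holds. So $d_p\circ\sigma$ satisfies the second order comparison inequality almost everywhere. Moreover $d_p$ is semiconcave near each point $x\neq p$ of $U$. Indeed, it is there the minimum of $d_p(q)+|q\,\cdot|$ over $q$ in a small sphere about $x$. Hence the inequality holds in the sense of distributions. Letting $\kappa'\to\kappa$, we get point-on-side comparison for $p$ and every subsegment of $\sigma$. By continuity this holds for all $p$ near $y_0$.

By Lemma \ref{avoid}, the endpoints of such paths $\sigma$ are dense among pairs of points near $y_0$. Passing to limits, any two points near $y_0$ are joined by a shortest path with the same comparison property. Angles between such paths exist and dominate the comparison angles, and adjacent angles have sum $\le\pi$. The four-point condition near $y_0$ follows as in \cite[2.8]{BGP}. Thus $y_0\in U$, a contradiction.

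Hence $U=Y$, and $Y\in\Alex^n(\kappa)$ by the globalization theorem of \cite{BGP}.
\end{proof}

\begin{proof}[\bf Proof of Corollaries \ref{max} and \ref{simplex}]
A boundary gluing preserves volume by \eqref{quot}. Conversely, an Alexandrov space as in Corollary \ref{max} is a boundary gluing satisfying (P) and (T), by Theorem \ref{LV} applied with a common lower curvature bound. So Corollary \ref{max} follows from Theorem A.

In Corollary \ref{simplex}, (P) holds because the metrics agree on common faces. The tangent cones of $Y$ are Euclidean polyhedral cones whose links are PL spheres. By the polyhedral criterion \cite[2.9]{BGP}, they are all nonnegatively curved exactly when the angle condition holds. Now apply Theorem A.
\end{proof}

\end{document}
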